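\documentclass[10pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\pf}{\par\noindent{$\vdash$\ \ \ }}
\newcommand{\qed}{{\nopagebreak\hfill$\dashv$\par\bigskip}}
\newcommand{\bt}{\mathbb T}
\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathop{\rm vol}}
\newcommand{\depth}{\mathop{\rm depth}}
\newcommand{\id}{{\rm id}}
\newcommand{\mce}{\mathcal E}
\newcommand{\mcd}{\mathcal D}

\title{Measure Isomorphism Detects\\ the Dimension of Smooth Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Von Neumann asked which measure preserving transformations have smooth models. This paper shows that no single dimension suffices for those that do. We define an isomorphism invariant that bounds the dimension of every smooth model from below, and for each $d\ge4$ we build an ergodic diffeomorphism of the $d$-torus that has no smooth model of dimension less than $d-3$. The same invariant shows that a countable product of explicit real-analytic diffeomorphisms has no smooth model at all.
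\end{abstract}

\tableofcontents

\section{Introduction}

The paper of 1932 in which von Neumann posed the isomorphism problem also suggests that abstract measure preserving systems might have differentiable models \cite{vN}. An isomorphism is only required to be measurable, so nothing in its definition respects the dimension of the phase space. Many results indicate that dimension is indeed forgotten. Ergodic automorphisms of tori of all dimensions are Bernoulli \cite{Kz}, and so are certain diffeomorphisms of the disc \cite{K79}. Anosov and Katok \cite{AK} modeled certain ergodic translations of tori, even of infinite dimensional tori, by diffeomorphisms of the disc. Lind and Thouvenot \cite{LT} modeled every ergodic system of finite entropy on $\bt^2$, both by an area preserving homeomorphism and by a hyperbolic automorphism with a possibly singular invariant measure. Foreman and Weiss \cite{FW} proved that the ergodic diffeomorphisms of $\bt^2$ are already so varied that isomorphism between them is not a Borel relation.

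Results in the opposite direction are few. Kushnirenko \cite{Ku} showed that a smooth system has finite entropy. A volume preserving diffeomorphism of the circle is conjugate to an isometry. By Pesin's theory \cite{Pe}, a weakly mixing surface diffeomorphism of positive entropy is Bernoulli, so the smooth non-Bernoulli $K$-systems of \cite{K80} have no models on surfaces. (See \cite{FK} for a survey.) In September 2026 a preprint of OpenAI \cite{OAI} gave a zero entropy ergodic system that is not isomorphic to any $C^\infty$-diffeomorphism preserving a smooth positive density. The obstruction found there has the same form in every dimension, so it does not compare one dimension with another. To our knowledge, no smooth ergodic system has been shown to need more than three dimensions. This leaves the question:

\begin{center}
Is there one dimension in which every smooth ergodic system has a smooth model?
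\end{center}

We show that there is not, and that for some systems almost none of the dimensions can be removed. A \emph{smooth system} will be a triple $(M,\mu,F)$, where $M$ is a compact manifold, possibly with boundary, $F$ is a $C^{1+\beta}$-diffeomorphism for some $\beta>0$, and $\mu$ is an invariant probability that is absolutely continuous with respect to volume. We do not assume that $\mu$ is ergodic. The \emph{dimension} of the system is that of $M$.

\begin{theorem}\label{main}
For every $d\ge4$ there is an ergodic volume preserving $C^\infty$-diffeomorphism of $\bt^d$, of zero entropy, that is not isomorphic to any smooth system of dimension less than $d-3$. It is not even a factor of such a system. When $d$ is even, $d-3$ can be replaced by $d-2$.
\end{theorem}

Call the least dimension of a smooth system isomorphic to $T$ the \emph{smooth dimension} of $T$.

\begin{corollary}
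For each $k\ge1$, one of the numbers $2k$, $2k+1$, $2k+2$ is the smooth dimension of an ergodic transformation of zero entropy. No compact manifold carries models of all smooth ergodic systems.
\end{corollary}

Taking the product with a hyperbolic automorphism of $\bt^2$ gives examples of positive entropy and arbitrarily large smooth dimension.

The examples in Theorem \ref{main} have zero entropy, and all their Lyapunov exponents vanish almost everywhere, so the dimension has to be read from something else. In Section \ref{cascades} we attach to every measure preserving transformation $T$ a number $\depth(T)\in\{0,1,\dots,\infty\}$. It counts how deeply long periods of slow entropy production, each followed by an almost exact repetition, can be nested in one another. It is an isomorphism invariant and does not increase on passing to a factor. Theorem \ref{main} comes from two more precise statements.

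\begin{theorem}\label{inequality}
If $(M,\mu,F)$ is a smooth system then $\dim M\ge 2\depth(F)$.
\end{theorem}

\begin{theorem}\label{sharp}
For each $k\ge1$ there is an ergodic volume preserving $C^\infty$-diffeomorphism of $\bt^{2k+2}$ of zero entropy and of depth at least $k$.
\end{theorem}

Thus the inequality in Theorem \ref{inequality} is sharp up to an additive constant.

Large depth also occurs in systems given by a formula. Let $g_t$ be the suspension flow of the automorphism $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of $\bt^2$, acting on its three dimensional mapping torus $Y$. For $\alpha\in\bt$ define a real-analytic volume preserving diffeomorphism of $\bt\times Y$ by
\begin{equation}\label{formula}
T_\alpha(z,y)=(z+\alpha,\;g_{\psi(z)}y),\qquad \psi(z)=\frac{2\cos2\pi z-1}{5-4\cos2\pi z}.
\end{equation}

\begin{theorem}\label{analytic}
For a residual set of sequences $(\alpha_i)\in\bt^{\mathbb N}$ and every $k$, the product $T_{\alpha_1}\times\dots\times T_{\alpha_k}$ is ergodic, has zero entropy and has depth at least $k$. Its smooth dimension therefore lies between $2k$ and $4k$.
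\end{theorem}

\begin{corollary}\label{nomodel}
For these sequences $\prod_{i}T_{\alpha_i}$ is ergodic, has zero entropy and is not a factor of any smooth system. In particular, having a smooth model is not preserved by countable products.
\end{corollary}

Corollary \ref{nomodel} contains the theorem of \cite{OAI}. It also covers the version of the realization problem stated in \cite{FW}, where the invariant measure need only be equivalent to volume; that version is left aside in \cite{OAI}. By \cite{LT}, absolute continuity cannot be dropped from Theorems \ref{main} and \ref{inequality}.

Several of our tools have earlier sources. Measuring complexity by Hamming balls goes back to Katok and Thouvenot \cite{KT}. The work closest to our Sections \ref{exponents} and \ref{gaps} is \cite{OAI}. It also controls derivatives at finite times by telescoping second moments over dyadic scales, and it also uses a determinant identity to join the past of one orbit to the future of another. What is new here is an estimate in which the past is arbitrarily longer than the future, and its use to find many exponents of different sizes at one point. The linear algebra in Lemma \ref{green} is related to the avalanche principle \cite{GS} and to finite time shadowing \cite{CP}. The maps $T_\alpha$ are smooth versions of the deterministic walks in random scenery studied in \cite{Aa,DP,CV}. Theorem \ref{sharp} uses the method of approximation by conjugacy \cite{AK} together with Katok's Bernoulli map \cite{K79}.

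We leave two questions open.
\begin{description}
\item[Problem 1] Is every positive integer the smooth dimension of an ergodic transformation? Our lower bound misses the dimension of the torus by two or three.
\item[Problem 2] Is the smooth dimension unbounded among mixing diffeomorphisms? Positive depth requires a rigid partition, so a different invariant is needed.
\end{description}

\section{An Outline of the Argument}

Suppose that a partition has about $e^{\theta m}$ essentially different names of length $m$, and that its names repeat after a much longer time $\tau$. We call this an \emph{episode}. To produce the names, a diffeomorphism has to expand some direction. To produce the same names twice, it has to contract that direction in between. Reversing a direction that expands at rate $\lambda$ lowers the finite time Lyapunov exponents by about $\lambda$. The exponents are bounded, so fast directions can be reversed only a few times, and in a long run of episodes most are carried by slow directions. If each episode of one partition contains a long run of episodes of a second partition, and so on, then directions of many different speeds must be present together.

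The proof follows these lines.
\begin{enumerate}
\item (Section \ref{exponents}) A bounded monotone quantity $\mce(n)$ controls the derivative at time scale $n$. On a range of scales over which $\mce$ hardly drops, most orbits have well defined finite time exponents.
\item (Section \ref{gaps}) If these exponents avoid an interval $(\gamma,\Gamma)$, then the next $m$ symbols of a name are independent of the long past, up to a factor $e^{C\gamma m}$. This is incompatible with an episode whose rate $\theta$ is much larger than $\gamma$.
\item (Section \ref{pf inequality}) From $k$ nested runs of episodes we select $k$ nested ranges of scales on which $\mce$ drops very little. Item 2 then gives a point with an exponent in each of $k$ disjoint positive intervals. Reversing time gives $k$ negative exponents at the same point.
\item (Sections \ref{examples} and \ref{tori}) An episode is produced by drifting slowly along a Bernoulli system and then cancelling the drift. The drift is steered by two further coordinates. In Theorem \ref{analytic} every level of the nesting has its own steering coordinates. In Theorem \ref{sharp} the Bernoulli system of each level acts on the steering coordinates of the level outside it, so each level costs only two dimensions.
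\end{enumerate}

\section{Preliminaries}

\subsection{Names}

Transformations are invertible and preserve a probability $\nu$ on a standard space $X$. We view a finite partition $P$ as a function from $X$ to a finite alphabet. The \emph{name} of $x$ on an interval of integers $I$ is the word $(P(T^tx))_{t\in I}$. The distance $\bar d$ between two words of the same length is the proportion of places at which they differ.

In the \emph{weak topology}, $T_n\to T$ if $\nu(T_nA\,\triangle\,TA)\to0$ for all measurable $A$. On volume preserving diffeomorphisms it is coarser than the $C^\infty$-topology. The ergodic transformations form a $G_\delta$ set in it \cite{Ha}. The condition that the identity be a weak limit of positive powers of $T$ is also $G_\delta$. It implies that $T$ has zero entropy, because every partition is then measurable with respect to its own past.

\subsection{Smooth Systems}

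For a smooth system $(M,\mu,F)$ we write $d=\dim M$, assume that $\beta\le1$, and fix a Riemannian metric of total volume one. We fix $\Lambda\ge1$ with $\|DF^{\pm1}\|\le e^\Lambda$. The letter $C$ denotes constants that depend only on $F$ and the metric. The singular values of a linear map $A$ are $s_1(A)\ge\dots\ge s_d(A)$.

If $M$ has a boundary we regard it as a subset of its double, on which we put the metric. We extend $F$ to a $C^{1+\beta}$-diffeomorphism between neighborhoods of $M$, and define $F$ and $F^{-1}$ measurably elsewhere. Only orbit segments that stay close to an orbit in $M$ will be used, so these choices do not matter.

\subsection{Bernoulli Systems}

Hyperbolic automorphisms of $\bt^2$ are Bernoulli \cite{Kz}. Katok \cite{K79} constructed an area preserving $C^\infty$ Bernoulli diffeomorphism of the closed disc that agrees with the identity to infinite order along the boundary. By the theorems of Smale \cite{Sm} and Moser \cite{Mo}, every compactly supported area preserving diffeomorphism of an open disc is smoothly isotopic to the identity through such diffeomorphisms. Placing Katok's map on a slightly smaller disc inside a given one yields:

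\begin{fact}\label{katok}
Let $D$ be a smooth closed disc with an area form, and let $\eps'>0$. There is a smooth path $(\varphi_t)_{t\in\br}$ of area preserving diffeomorphisms, supported in a compact subset of the interior of $D$, with $\varphi_0=\id$ and $\varphi_{t+1}=\varphi_t\varphi_1$, such that $\varphi_1$ is Bernoulli on an invariant set of area greater than $(1-\eps')|D|$.
\end{fact}

The next lemma says that a slow walk along a Bernoulli system has many names, even if the partition that is read changes with time.

\begin{lemma}\label{scenery}
Let $g$ be a Bernoulli transformation of $(Y,\lambda)$, let $\mathcal K$ be a family of sets that is totally bounded for the metric $\lambda(K\triangle K')$, and let $0<\eps'<1$. There is a $\kappa>0$ with the following property. Suppose that $n_0,\dots,n_{m-1}$ are integers, none occurring more than $L$ times. Suppose that $K_0,\dots,K_{m-1}\in\mathcal K$, and that $1/3\le\lambda(K_t)\le2/3$ for at least $9m/10$ values of $t$. Then there is a set $Y'$ with $\lambda(Y')\ge1-\eps'$ such that for every word $w$,
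\[
\lambda\bigl\{y\in Y':\bar d\bigl((1_{K_t}(g^{n_t}y))_{t<m},w\bigr)\le1/10\bigr\}\le e^{-\kappa m/L}.
\]
\end{lemma}

\pf Represent $g$ as the shift of an independent process. There is an $r$ such that every $K\in\mathcal K$ is within $\eps'/20$ of a set $K^*$, taken from a fixed finite list, that depends only on the coordinates in $[-r,r]$. Let $Y'$ be the set of $y$ for which replacing each $K_t$ by $K_t^*$ changes at most $m/20$ symbols. By Markov's inequality $\lambda(Y')\ge1-\eps'$.

Let $Z(y)$ be the number of $t$ with $1_{K_t^*}(g^{n_t}y)\ne w_t$. Its mean is at least $\frac9{10}(\frac13-\frac1{20})m\ge m/4$, while $Z\le3m/20$ on the set in question. Changing the $i^{th}$ coordinate of $y$ changes $Z$ by at most some $c_i\le(2r+1)L$, where $\sum c_i\le(2r+1)m$. The bounded differences inequality \cite{McD} bounds the probability of a downward deviation of $m/10$ by $\exp(-2(m/10)^2/\sum c_i^2)$. So $\kappa=1/(50(2r+1)^2)$ works.\qed

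\section{Cascades}\label{cascades}

\begin{definition}
Let $P$ be a finite partition of $(X,\nu,T)$.
\begin{enumerate}
\item $P$ is \emph{$(\theta,\eps)$-spread at length $m$} if there is a set $X'$ with $\nu(X')>1-\eps$ such that, for every word $w$, the set of $x\in X'$ whose name on $[0,m)$ is at $\bar d$-distance at most $1/10$ from $w$ has measure less than $e^{-\theta m}$.
\item $P$ is \emph{$\eps$-rigid at time $\tau$} if $\nu\{x:P(T^\tau x)\ne P(x)\}<\eps$.
\end{enumerate}
\end{definition}

Each of these properties holds for $T^{-1}$ if it holds for $T$.

\begin{definition}\label{def cascade}
Let $\eps,\sigma\in(0,1)$ and let $J$ be a finite interval of positive integers. We define by induction on $k$ what it means for $J$ to \emph{contain an $(\eps,\sigma)$-cascade} for a list of partitions $(P_1,\dots,P_k)$.

For the empty list it means that $\max J\ge2^{\sigma^{-10}}\min J$.

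For $k\ge1$ it means that there are at least $\sigma^{-8}$ quadruples $(\theta,a,b,\tau)$, called \emph{episodes}, with $0<\theta<\sigma/8$ and integers $a\le b\le\tau$, such that the intervals $[a,8\tau]$ are pairwise disjoint subsets of $J$ and each episode satisfies:
\begin{enumerate}
\item $P_1$ is $(\theta,\eps)$-spread at every length $m\in[a,b]$,
\item $P_1$ is $\eps$-rigid at time $\tau$,
\item $[a,b]$ contains an $(\eps,\theta)$-cascade for $(P_2,\dots,P_k)$.
\end{enumerate}
\end{definition}

\begin{definition}
$\depth(T)$ is the supremum of the $k$ for which there are finite partitions $P_1,\dots,P_k$ such that, for all $\eps,\sigma\in(0,1)$, some interval contains an $(\eps,\sigma)$-cascade for $(P_1,\dots,P_k)$.
\end{definition}

Pulling back partitions shows that $\depth(T)\le\depth(S)$ whenever $T$ is a factor of $S$. A cascade consists of finitely many strict inequalities, each concerning finitely many iterates of $T$. Keeping the partitions and the sets $X'$ fixed, we see:

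\begin{lemma}\label{open}
An episode or a cascade for $T$ remains one for all transformations in a weak neighborhood of $T$.
\end{lemma}

\section{Exponents at Finite Times}\label{exponents}

Throughout Sections \ref{exponents}--\ref{pf inequality} we fix a smooth system $(M,\mu,F)$.

\begin{definition}
A point $x$ is \emph{$(\eta;m,n)$-regular with exponents $\chi_1\ge\dots\ge\chi_d$} if for all $i$ and all integers $-n\le a\le b\le n$,
\[
\bigl|\log s_i(D_{F^ax}F^{b-a})-(b-a)\chi_i\bigr|\le\eta\max(|a|,|b|,m).
\]
\end{definition}

Such a point is also $(\eta;m,n)$-regular for $F^{-1}$, with exponents $-\chi_d\ge\dots\ge-\chi_1$.

Put $S_j(x,n)=\log\|\bigwedge^jD_xF^n\|=\sum_{i\le j}\log s_i(D_xF^n)$. This is subadditive along orbits, and $|S_j(x,n)|\le d\Lambda n$. For $n$ a power of two let
\[
\mce(n)=\sum_{j=1}^d\int\Bigl(\frac{S_j(x,n)}n+d\Lambda\Bigr)^2d\mu(x).
\]
For other $n$ let $\mce(n)$ be the value at the largest power of two below $n$. By subadditivity and convexity each of the $d$ summands is non-increasing in $n$. Also $0\le\mce\le C$.

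\begin{lemma}\label{regular}
There is a constant $C_0$ with the following property. Let $p<q$ be powers of two, let $0<\eta<1$, and suppose that $C_0p/\eta\le m\le n\le q/4$. Then outside a set of measure at most $C_0\eta^{-1}(\mce(p)-\mce(q))^{1/2}$, every $x$ is $(\eta;m,n)$-regular with the exponents
\begin{equation}\label{chi}
\chi_i(x)=p^{-1}\log s_i(D_xF^p).
\end{equation}
\end{lemma}

\pf Write $\phi=\mce(p)-\mce(q)$ and $N=q/p$. Taking $C_0$ large, we may assume that $N\ge100$. Fix $j$. For an interval of integers $I\subseteq[0,N)$ put
\[
Y(I)=p^{-1}S_j(F^{p\min I}x,\,p|I|)+d\Lambda|I|\ge0,\qquad X_i=Y(\{i\}).
\]
Let $\bar X$ be the average of the $X_i$ and let $\bar Y=Y([0,N))/N$. Then $0\le\bar Y\le\bar X$, and so
\[
\int\Bigl(\frac1N\sum_i(X_i-\bar X)^2+(\bar X-\bar Y)^2\Bigr)d\mu\le\int(X_0^2-\bar Y^2)\,d\mu\le\phi.
\]
Define
\[
\Delta(I)=\sum_{i\in I}|X_i-\bar X|+\Bigl(\sum_{i\in I}X_i-Y(I)\Bigr).
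\]
Then $\Delta\ge0$ and $\int\Delta([0,N))\,d\mu\le2N\sqrt\phi$. By the subadditivity of $Y$, the sum of $\Delta$ over disjoint subintervals of $I$ is at most $\Delta(I)$.

Let $\lambda=\eta/40$. Call an index \emph{bad} if it lies in an interval $I$ with $\Delta(I)>\lambda|I|$. The bad indices are covered by two families of disjoint such intervals, so there are at most $2\Delta([0,N))/\lambda$ of them. Hence some fixed $i_0\in[N/3,2N/3]$ is bad only on a set of measure at most $16\sqrt\phi/\lambda$.

Suppose that $i_0$ is not bad for $x$. Then $|X_{i_0}-\bar X|\le\lambda$. If $i_0\in I$ and $J\subseteq I$ then $|Y(J)-|J|\bar X|\le\Delta(J)\le\lambda|I|$. Therefore
\[
\bigl|Y(J)-|J|X_{i_0}\bigr|\le2\lambda|I|.
\]
Put $x'=F^{pi_0}x$. Given $-n\le a\le b\le n$, let $R=\max(|a|,|b|,m)$. Take for $I$ the interval of radius $\lceil R/p\rceil$ about $i_0$. It lies in $[0,N)$ and has at most $5R/p$ elements. Rounding $a$ and $b$ to multiples of $p$ gives
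\[
\bigl|S_j(F^ax',b-a)-(b-a)p^{-1}S_j(x',p)\bigr|\le10\lambda R+4d\Lambda p\le\eta R/2,
\]
provided that $C_0\ge16d\Lambda$. Since $\mu$ is invariant, this holds for all $x'$ outside a set of measure $16\sqrt\phi/\lambda$. Now intersect over $j$ and use $\log s_i=S_i-S_{i-1}$.\qed

\section{Understanding Gaps}\label{gaps}

In this section $\gamma,\Gamma,m,n$ are numbers with
\begin{equation}\label{standing}
0<8\gamma\le\Gamma\le\Gamma_0,\qquad\gamma^{-3}\le m\le n,
\end{equation}
where $m,n$ are integers and $\Gamma_0<1$ is a small constant depending only on $F$. Note that $\gamma^2m\ge1/\Gamma_0$ and $\gamma m\ge m^{2/3}$.

\begin{definition}
A point \emph{has a gap} for $(\gamma,\Gamma,m,n)$ if it is both $(\gamma^3;m,m)$-regular and $(\Gamma^3;m,n)$-regular with the same exponents, and none of these exponents lies in $(\gamma,\Gamma)$.
\end{definition}

The errors allowed in the long past may be far larger than $\gamma$. We compensate for them with the weights
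\[
r_t=\begin{cases}\exp(-3\gamma m+\Gamma t/2)&-n\le t\le0,\\ \exp(-3\gamma m+2\gamma t)&0\le t\le m.\end{cases}
\]
They increase with $t$ and are at most $e^{-\gamma m}$.

Fix a point $x$ with a gap. Write $x_t=F^tx$ and $E_t=T_{x_t}M$, and let $A(s,t):E_s\to E_t$ be the derivative of $F^{t-s}$. On $E_t$ put $|v|_t=|v|/r_t$. In these norms $A(s,t)$ has norm at most $e^{2\Lambda|t-s|}$.

\subsection{The Linear Equation}

For a sequence $v=(v_t)_{-n\le t\le m}$ with $v_t\in E_t$, define
\[
(Lv)_t=v_t-A(t-1,t)v_{t-1},\qquad-n<t\le m.
\]
Put $t^-=\max(-t,0)$ and $K_t=\exp(\beta(\gamma m+\Gamma t^-)/4)$.

\begin{lemma}\label{green}
For $-n<t\le m$ and $\xi\in E_t$ there is a sequence $v$ such that $(Lv)_t=\xi$, all other entries of $Lv$ vanish, and $\sum_s|v_s|_s\le K_t|\xi|_t$.
\end{lemma}

\pf Solutions exist, for instance by solving forward in time. Let $K_t^*$ be the best constant that can be put in place of $K_t$, and let $Z=\max_tK_t^*/K_t<\infty$. It is enough to prove that $K_t^*\le(1/2+Z/2)K_t$ for all $t$.

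Let $c=\beta/(32\Lambda)$ and $\ell=\lfloor c(\gamma m+\Gamma t^-)\rfloor$, and put $a=t-\ell$, $b=t+\ell$. For small $\Gamma_0$ the number $\ell$ is large, $\ell\ge c(\gamma m+\Gamma t^-)/2$, and
\[
e^{4\Lambda\ell}\le K_t^{1/2}\le K_t/2.
\]
If $b>m$, take $v_s=A(t,s)\xi$ for $s\ge t$ and $v_s=0$ for $s<t$. If $a\le-n$, take $v_s=-A(t,s)\xi$ for $s<t$ and $v_s=0$ for $s\ge t$. In either case $K_t^*\le e^{4\Lambda\ell}$. So assume that $-n<a$ and $b\le m$. There are two cases.
\begin{enumerate}
\item $a\ge-m$. Put $\omega=\gamma^3m$ and $\lambda=\gamma$.
\item $a<-m$. Put $\omega=\Gamma^3|a|$ and $\lambda=\Gamma$. Since $\ell\le(m+t^-)/10$, in this case $t^->m/2$, $b<0$ and $|a|\le2t^-$.
\end{enumerate}
In both cases the regularity estimates hold on $[a,t]$, $[t,b]$ and $[a,b]$ with error at most $\omega$, and
\begin{equation}\label{small}
\omega\le(4\Gamma_0/c)\,\lambda\ell,\qquad\lambda\ell\ge c/(2\Gamma_0).
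\end{equation}
The numerical inequalities below follow from (\ref{small}) when $\Gamma_0$ is small.

Let $u$ be the number of exponents that are at least $\Gamma$. Put $D_1=A(a,t)$ and $D_2=A(t,b)$. Let $U\subseteq E_t$ be spanned by the first $u$ left singular vectors of $D_1$, and $V\subseteq E_t$ by the last $d-u$ right singular vectors of $D_2$. We claim that
\begin{equation}\label{split}
\xi=\xi^U+\xi^V,\qquad\xi^U\in U,\quad\xi^V\in V,\quad|\xi^U|,|\xi^V|\le4e^{3d\omega}|\xi|.
\end{equation}
This is trivial if $u=0$ or $u=d$. Otherwise $\bigwedge^uD_j/\|\bigwedge^uD_j\|$ differs from an operator of rank one and norm one by
\[
s_{u+1}(D_j)/s_u(D_j)\le e^{2\omega-7\Gamma\ell/8}.
\]
The product of these two rank one operators has norm $\Delta$, the absolute value of the determinant of the orthogonal projection of $U$ to $V^\perp$. Hence
\[
e^{-3d\omega}\le\frac{\|\bigwedge^u(D_2D_1)\|}{\|\bigwedge^uD_2\|\,\|\bigwedge^uD_1\|}\le\Delta+2e^{2\omega-7\Gamma\ell/8},
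\]
and $\Delta\ge e^{-3d\omega}/2$. The singular values of a projection are at most one, so each of them is at least $\Delta$. This gives (\ref{split}).

Define $v_s=-A(t,s)\xi^U$ for $a\le s<t$, $v_s=A(t,s)\xi^V$ for $t\le s<b$, and $v_s=0$ elsewhere. Then
\[
\sum_s|v_s|_s\le8\ell e^{2\Lambda\ell+3d\omega}|\xi|_t\le e^{4\Lambda\ell}|\xi|_t.
\]
We have $(Lv)_t=\xi$. The only other non-zero entries of $Lv$ are $-A(t,a)\xi^U$ at $a$ and $-A(t,b)\xi^V$ at $b$. Now $r_t/r_a\le e^{\Gamma\ell/2}$, while $r_b/r_t$ is at least $e^{2\gamma\ell}$ in case 1 and equals $e^{\Gamma\ell/2}$ in case 2. Therefore
\begin{align*}
|A(t,a)\xi^U|_a&\le4e^{(3d+1)\omega-\Gamma\ell/2}|\xi|_t\le\tfrac14e^{-\Gamma\ell/4}|\xi|_t,\\
|A(t,b)\xi^V|_b&\le4e^{(3d+1)\omega-3\lambda\ell/8}|\xi|_t\le\tfrac14|\xi|_t.
\end{align*}
Remove these two entries by subtracting the best solutions at $a$ and at $b$. Since $K_a\le e^{\Gamma\ell/4}K_t$ and $K_b\le K_t$, we obtain
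\[
K_t^*\le\tfrac12K_t+\tfrac14e^{-\Gamma\ell/4}ZK_a+\tfrac14ZK_b\le(\tfrac12+\tfrac12Z)K_t.
\]
\qed

\subsection{The Volume of Bowen Balls}

Let $I$ be one of the intervals $I^-=[-n,0]$, $I^+=[0,m]$ and $I^0=[-n,m]$. Define a metric by
\[
\varrho_I(y,z)^2=\sum_{t\in I}\mathrm{dist}(F^ty,F^tz)^2/r_t^2,
\]
and let $B_I(x,R)$ be its open ball of radius $R$ about $x$. The linearization of $\varrho_I^2$ at $x$ is the quadratic form $Q_I(\xi)=\sum_{t\in I}|A(0,t)\xi|_t^2$ on $E_0$. Put $J_I(x)=(\det Q_I)^{1/2}$, the determinant being taken with respect to the Riemannian inner product.

\begin{lemma}\label{volume}
If $x$ has a gap then:
\begin{enumerate}
\item $C^{-1}\le J_I(x)\vol B_I(x,R)\le C$ for each of the three intervals and all $R\in[1/2,3]$,
\item $J_{I^-}(x)J_{I^+}(x)\le Ce^{4d\gamma m}J_{I^0}(x)$.
\end{enumerate}
\end{lemma}

\pf To prove item 1, write $F$ in exponential charts along the orbit:
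\[
f_t=\exp_{x_t}^{-1}\circ F\circ\exp_{x_{t-1}}=A(t-1,t)+N_t,\qquad N_t(0)=0,\quad\|DN_t(v)\|\le C|v|^\beta.
\]
Let $\mathcal H$ be the space of sequences $(v_t)_{t\in I}$ with the Hilbert norm $\|v\|^2=\sum|v_t|_t^2$. Let $\mathcal H'$ be the same space with the first index omitted. On the ball $\Omega$ of radius $10$ in $\mathcal H$ define $(Nv)_t=N_t(v_{t-1})$. Then $L$ and $N$ take values in $\mathcal H'$, and
\[
B_I(x,R)=\{\exp_xv_0:Lv=Nv,\ \|v\|<R\}.
\]

Apply Lemma \ref{green} to an orthonormal basis of each $E_t$, restrict the resulting sequences to $I$, and project them orthogonally to $(\ker L)^\perp$. This gives a linear map $G:\mathcal H'\to(\ker L)^\perp$ with $LG=\id$, whose restriction to $E_t$ has norm at most $dK_t$. Put
\[
\Psi=\id-GN,\qquad\text{so that}\quad L\Psi=L-N.
\]
On $\Omega$ the derivative of $GN$ is a sum over $t$ of operators of rank at most $d$ and norm at most $CK_tr_t^\beta$. Moreover
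\begin{equation}\label{trace}
\sum_tK_tr_t^\beta\le e^{-3\beta\gamma m/4}\Bigl(m+\sum_{t\le0}e^{-\beta\Gamma|t|/4}\Bigr)\le Cm\exp(-3\beta m^{2/3}/4),
\end{equation}
which tends to zero with $\Gamma_0$. So we may assume that $D\Psi-\id$ has trace norm at most $1/10$ on $\Omega$. It follows that $\Psi$ fixes $0$, changes distances by factors between $9/10$ and $11/10$, and has Jacobian in $[1/2,2]$. By the contraction principle its image contains the ball of radius $9$.

The solutions of $Lv=Nv$ are the points that $\Psi$ sends to $\ker L$. Write them as $v(w)=\Psi^{-1}(w)$ with $w\in\ker L$. Those with $\|v\|<R$ correspond to a set of $w$ lying between the balls of radii $9R/10$ and $11R/10$ in $\ker L$. The map $w\mapsto v(w)_0$ is one-to-one, because an orbit is determined by its position at time $0$. We compare its Jacobian with that of the linear map $w\mapsto w_0$.

Let $\Theta(v)=(v_0,(L-N)v)$ and $\Theta_0(v)=(v_0,Lv)$. List the times in the order $0,1,2,\dots$ followed by $-1,-2,\dots$. Then $D\Theta$ is block triangular. Its diagonal blocks are identities and the maps $-Df_t(v_{t-1})$ for $t\le0$. By (\ref{trace}), $\det D\Theta/\det\Theta_0\in[1/2,2]$. Now use coordinates $w+G\xi$ on $\mathcal H$, with $w\in\ker L$ and $\xi\in\mathcal H'$. Both $\Theta\circ\Psi^{-1}$ and $\Theta_0$ have second component $\xi$. The ratio of their Jacobians at $\xi=0$ is therefore the ratio of the Jacobians of $w\mapsto v(w)_0$ and $w\mapsto w_0$. This ratio lies in $[1/4,4]$.

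Finally, $w\mapsto w_0$ sends the unit ball of $\ker L$ onto the ellipsoid $\{Q_I<1\}$, whose volume is a constant multiple of $1/J_I(x)$. This proves item 1.

For item 2 write $Q^\pm=Q_{I^\pm}$. Given $\xi\in E_0$, take $v$ from Lemma \ref{green} with $t=0$, and put $\xi^+=v_0$ and $\xi^-=\xi-v_0$. Then $v_s=A(0,s)\xi^+$ for $s\ge0$ and $v_s=-A(0,s)\xi^-$ for $s<0$. Since $|\xi^-|_0\le2K_0|\xi|_0$,
\[
Q^+(\xi^+)+Q^-(\xi^-)\le5K_0^2|\xi|_0^2\le5e^{8\gamma m}|\xi|^2.
\]
The minimum of the left side over all decompositions $\xi=\xi^++\xi^-$ is the quadratic form $((Q^+)^{-1}+(Q^-)^{-1})^{-1}$. Its determinant is $\det Q^+\det Q^-/\det(Q^++Q^-)$, and this is therefore at most $(5e^{8\gamma m})^d$. As $Q^++Q^-\le2Q_{I^0}$, item 2 follows.\qed

\subsection{Gaps Exclude Episodes}

\begin{proposition}\label{nogap}
Let $P$ be a finite measurable partition of $M$ and let $\eps>0$. There is a $\Gamma_1\in(0,\Gamma_0]$ with the following property. Suppose that $(\gamma,\Gamma,m,\tau)$ satisfies (\ref{standing}) and that $\Gamma\le\Gamma_1$. Suppose that $P$ is $((4d+2)\gamma,\eps)$-spread at length $m$ and $\eps$-rigid at time $\tau$. Then every measurable set $Z$ of points having a gap for $(\gamma,\Gamma,m,\tau)$ satisfies $\mu(Z)\le65\eps$.
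\end{proposition}

\pf Choose $D$ so that the density of $\mu$ is at most $D$ outside a set of $\mu$-measure $\eps$. By Lusin's theorem there are a compact set $K$ with $\mu(K)>1-\eps/60$ and an $r>0$ such that points of $K$ at distance less than $r$ lie in the same atom of $P$. These choices depend only on $P$ and $\eps$. Since $\gamma m\ge\Gamma_1^{-2}$, we may assume that $2e^{-\gamma m}<r$.

Let $Z'$ be the set of $x\in Z$ such that:
\begin{enumerate}
\item the density of $\mu$ at $x$ is at most $D$, and $x$ lies in the set $X'$ from the definition of spread,
\item in each of the intervals $[0,m)$ and $[-\tau,-\tau+m)$ there are at most $m/60$ times $t$ with $F^tx\notin K$,
\item the names of $x$ on these two intervals differ in at most $m/60$ places.
\end{enumerate}
By Markov's inequality, $\mu(Z\setminus Z')\le(2+2+60)\eps$.

Write $\varrho^\pm$ and $B^\pm$ for the metrics and balls of $I^\pm$, with $n=\tau$. Choose maximal $1$-separated subsets $\{x_i\}$ and $\{y_j\}$ of $Z'$ for $\varrho^-$ and $\varrho^+$ respectively. Partition $Z'$ into measurable sets $U_i\subseteq B^-(x_i,1)$, and also into measurable sets $V_j\subseteq B^+(y_j,1)$. Put
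\[
a_i=\vol B^-(x_i,1/2),\qquad b_j=\vol B^+(y_j,1/2).
\]
By disjointness, $\sum a_i\le1$ and $\sum b_j\le1$.

Suppose that $z\in U_i\cap V_j$. Then $U_i\cap V_j\subseteq B_{I^0}(z,3)$, $B^-(z,1)\subseteq B^-(x_i,2)$ and $B^+(z,1)\subseteq B^+(y_j,2)$. Lemma \ref{volume}, applied at $z$, $x_i$ and $y_j$, gives
\begin{equation}\label{product}
\mu(U_i\cap V_j)\le CDe^{4d\gamma m}a_ib_j.
\end{equation}

Next we compare names. By item 2, the names of $z$ and $x_i$ on $[-\tau,-\tau+m)$ differ in at most $2m/60$ places. By item 3, their names on $[0,m)$ differ in at most $4m/60$ places. By item 2 again, the name on $[0,m)$ of any point of $V_j$ differs from that of $z$ in at most $2m/60$ places. So all points of all the $V_j$ that meet $U_i$ have names within $1/10$ of the name of $x_i$. Since $P$ is spread,
\begin{equation}\label{few}
\sum_{j:\,V_j\cap U_i\ne\emptyset}\mu(V_j)<e^{-(4d+2)\gamma m}.
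\end{equation}

The sets $V_j$ with $\mu(V_j)\le e^{-\gamma m}b_j$ have total measure at most $e^{-\gamma m}$. For the others $b_j<e^{\gamma m}\mu(V_j)$. So (\ref{product}) and (\ref{few}) give
\[
\mu(Z')\le e^{-\gamma m}+CDe^{(4d+1)\gamma m}e^{-(4d+2)\gamma m}\sum_ia_i\le(1+CD)e^{-\gamma m}.
\]
This is at most $\eps$ when $\Gamma_1$ is small.\qed

\section{The Proof of the Dimension Inequality}\label{pf inequality}

We now prove Theorem \ref{inequality}.

\pf Suppose that $P_1,\dots,P_k$ witness $\depth(F)\ge k\ge1$. Put $\eps=1/(1000k)$. Take an $(\eps,\sigma)$-cascade with $\sigma$ small in terms of $F$, $k$ and the partitions. In particular $\sigma$ is to be less than the number $\Gamma_1$ of Proposition \ref{nogap} for each $P_i$ and for both $F$ and $F^{-1}$.

Put $\theta_0=\sigma$. The cascade has at least $\theta_0^{-8}$ episodes of $P_1$, and their intervals $[a,8\tau]$ are disjoint. Since $\mce$ is bounded and non-increasing, it drops by at most $C\theta_0^8$ over one of these intervals. Choose that episode, pass to the cascade for $(P_2,\dots,P_k)$ inside it, and repeat. We obtain episodes $(\theta_i,a_i,b_i,\tau_i)$ of $P_i$, for $1\le i\le k$, with
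\[
\theta_i<\theta_{i-1}/8,\qquad[a_{i+1},8\tau_{i+1}]\subseteq[a_i,b_i],\qquad\mce(a_i)-\mce(8\tau_i)\le C\theta_{i-1}^8.
\]

Let $L=\lceil1/\theta_k\rceil$. Since $b_k\ge2^{\theta_k^{-10}}a_k$, the interval $[a_k,b_k]$ contains at least $\theta_k^{-8}$ intervals $[p,2^Lp]$ with disjoint interiors and with $p$ a power of two. Choose one with $\mce(p)-\mce(2^Lp)\le C\theta_k^8$. Put
\[
m=2^{L-2}p,\qquad\gamma_i=\theta_i/(4d+2)\quad(0\le i\le k).
\]
For small $\sigma$ we have $m\ge C_0p\gamma_k^{-3}$ and $m\ge\gamma_k^{-3}$. Also $m\in[a_i,b_i]$ for all $i$. Define the exponents $\chi_1(x),\dots,\chi_d(x)$ by (\ref{chi}), with this $p$.

Apply Lemma \ref{regular} with $q=2^Lp$ and $\eta=\gamma_k^3$. Apply it again for each $i$, with $\eta=\gamma_{i-1}^3$ and with $q$ the largest power of two not exceeding $8\tau_i$. The exceptional sets have measures at most $C\gamma_i^{-3}\theta_i^4\le C\sigma$, for $0\le i\le k$. So there is a measurable set $R$ with $\mu(R)\ge1-C(k+1)\sigma$ such that every $x\in R$ is $(\gamma_k^3;m,m)$-regular, and $(\gamma_{i-1}^3;m,\tau_i)$-regular for each $i$, all with the exponents $\chi_j(x)$.

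Let $Z_i^+$ be the set of $x\in R$ with no exponent in $(\gamma_i,\gamma_{i-1})$. Its points have a gap for $(\gamma_i,\gamma_{i-1},m,\tau_i)$. The partition $P_i$ is $(\theta_i,\eps)$-spread at length $m$ and $\eps$-rigid at time $\tau_i$. By Proposition \ref{nogap}, $\mu(Z_i^+)\le65\eps$. The same argument for $F^{-1}$ bounds the measure of the set $Z_i^-$ of $x\in R$ with no exponent in $(-\gamma_{i-1},-\gamma_i)$.

Since $130k\eps+C(k+1)\sigma<1$, some $x\in R$ lies in none of the sets $Z_i^\pm$. It has an exponent in each of $2k$ disjoint intervals. There are only $d$ exponents, so $d\ge2k$.\qed

\section{Real-Analytic Examples}\label{examples}

This section proves Theorem \ref{analytic}. Write $A$ for the toral automorphism, and write points of $Y$ as $(x,s)\in\bt^2\times[0,1)$, so that
\[
g_t(x,s)=(A^{\lfloor s+t\rfloor}x,\;s+t-\lfloor s+t\rfloor).
\]
Let $P$ be the partition of $\bt\times Y$ according to whether $x\in[0,1/2)\times\bt$.

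The function in (\ref{formula}) is $\psi(z)=\sum_{r\ge1}2^{-r}\cos2\pi rz$, and $|\psi|\le1$. For $\alpha=p/q$ in lowest terms,
\[
T_\alpha^q(z,y)=(z,g_{q\psi_q(z)}y),\qquad\psi_q(z)=\sum_{r\ge1}2^{-rq}\cos2\pi rqz.
\]
The function $\psi_q$ is analytic and not constant, and $|\psi_q|\le2^{1-q}$.

\begin{lemma}\label{rational}
Let $\eps>0$ and let $\alpha=p/q$ be in lowest terms.
\begin{enumerate}
\item For all small enough $\theta>0$, $P$ is $(\theta,\eps)$-spread for $T_\alpha$ at every length.
\item If $q2^{1-q}<\eps$ then $P$ is $\eps$-rigid for $T_\alpha$ at time $q$.
\end{enumerate}
\end{lemma}

\pf Choose $v\in(0,1]$ so that $|\psi_q|\ge v$ outside a set of measure less than $\eps/2$. Fix $z$ with $|\psi_q(z)|\ge v$, and fix $s$. The symbol at time $t$ is determined by $A^{n_t}x$, where $n_t=\lfloor s+\sum_{j<t}\psi(z+j\alpha)\rfloor$. The sum differs from $t\psi_q(z)$ by at most $2q$, so no integer occurs more than $(4q+2)/v$ times among the $n_t$. Item 1 follows from Lemma \ref{scenery} with $\eps'=\eps/2$, on integrating over $z$ and $s$.

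For item 2, note that $T_\alpha^q$ changes $x$ only if $s+q\psi_q(z)\notin[0,1)$.\qed

For $\vec\alpha\in\bt^k$ let $T_{\vec\alpha}=T_{\alpha_1}\times\dots\times T_{\alpha_k}$, and let $P_i$ be the partition $P$ read in the $i^{th}$ factor.

\begin{lemma}\label{dense}
For all $\eps,\sigma\in(0,1)$ and $a\ge1$, the set of $\vec\alpha$ for which some interval $[a,b]$ contains an $(\eps,\sigma)$-cascade for $(P_1,\dots,P_k)$ is open and dense in $\bt^k$.
\end{lemma}

\pf It is open by Lemma \ref{open}. We prove density by induction on $k$, the case $k=0$ being trivial. Let $U\subseteq\bt$ and $V\subseteq\bt^{k-1}$ be non-empty and open.

Pick a rational in $U$, and take $\theta<\sigma/8$ for it from item 1 of Lemma \ref{rational}. By induction we can shrink $V$ so that one interval $[a,b]$ contains an $(\eps,\theta)$-cascade for $(P_2,\dots,P_k)$ throughout $V$. Shrink $U$ about the rational so that, throughout $U$, $P_1$ is $(\theta,\eps)$-spread at all lengths in $[a,b]$. In the new $U$ pick a rational whose denominator $\tau\ge b$ is large enough for item 2, and shrink $U$ about it so that $P_1$ is $\eps$-rigid at time $\tau$ throughout $U$.

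Now $(\theta,a,b,\tau)$ is an episode for all parameters in $U\times V$. Replace $a$ by $8\tau+1$ and repeat, until there are at least $\sigma^{-8}$ episodes.\qed

\begin{lemma}\label{ergodic}
For a residual set of $\vec\alpha\in\bt^k$, $T_{\vec\alpha}$ is ergodic and has zero entropy.
\end{lemma}

\pf For $\alpha=p/q$ with $q$ large, $T_\alpha^q$ is close to the identity. So for a residual set of $\alpha$ the identity is a weak limit of positive powers of $T_\alpha$. Such a $T_\alpha$ has zero entropy, and so do products of such maps.

Let $h$ be continuous on $(\bt\times Y)^k$ and let $\eta>0$. The set of $\vec\alpha$ for which some ergodic average of $h$ is at $L^2$-distance less than $\eta$ from $\int h$ is open. It suffices to show that it is dense, and then to let $h$ and $\eta$ range over countable dense sets.

Take $\alpha_i=p_i/q_i$ in lowest terms, where the $q_i$ are large distinct primes, and put $Q=\prod q_i$. Over a point $(z_1,\dots,z_k)$ the map $T_{\vec\alpha}^Q$ acts on $Y^k$ as $g_{t_1}\times\dots\times g_{t_k}$, with $t_i=Q\psi_{q_i}(z_i)$. The level sets of $\psi_{q_i}$ are finite, so $1,t_1,\dots,t_k$ are almost surely rationally independent. Since $A$ is weakly mixing, the eigenfunctions of the flow are the functions $e^{2\pi ins}$, and so this product is ergodic. Hence the ergodic averages of $h$ converge to the average of $\int_{Y^k}h$ over the translates of $(z_1,\dots,z_k)$ by the finite group $\prod_i(q_i^{-1}\bz/\bz)$. When the $q_i$ are large this is uniformly close to $\int h$. Such $\vec\alpha$ are dense.\qed

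\section{Cascades on Tori}\label{tori}

Fix $k\ge1$ and $\eps\in(0,1/10)$, and put $\eps'=\eps/20$.

\subsection{Triangular Maps and Devices}

Let $\Sigma_0,\dots,\Sigma_k$ be copies of $\bt^2$. Write $\Sigma_{[i,j]}=\Sigma_i\times\dots\times\Sigma_j$, which is a point if $j<i$. A $C^\infty$-diffeomorphism of $\Sigma_{[i,j]}$ is \emph{triangular} if, for each $l$, its $\Sigma_l$-component depends only on the coordinates in $\Sigma_{[i,l]}$, and is an area preserving diffeomorphism of $\Sigma_l$ when the earlier coordinates are fixed. The triangular maps form a group and preserve volume. If $f$ is triangular on $\Sigma_{[j,k]}$, we write $\bar f$ for the map it induces on $\Sigma_j$.

Let $P^j$ be the partition of $\Sigma_{[0,k]}$ according to whether the $\Sigma_j$-coordinate lies in $[0,1/2)\times\bt$. For $H$ triangular on $\Sigma_{[0,k]}$ and $c\in\Sigma_{[0,j-1]}$, let $W(H,c)$ be the set of $y\in\Sigma_j$ such that the $\Sigma_j$-component of $H(c,y,\dots)$ lies in $[0,1/2)\times\bt$. This set has area $1/2$. It depends continuously on $c$ for the metric $|W\triangle W'|$.

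\begin{definition}
A \emph{family of cells} in $\Sigma_j$ is a finite family $\mcd$ of disjoint smooth closed discs. A pair $(c,y)\in\Sigma_{[0,j-1]}\times\Sigma_j$ is \emph{balanced} if $y$ lies in a cell $D$ with
\[
0.4\,|D|\le|W(H,c)\cap D|\le0.6\,|D|.
\]
The family is \emph{balanced for $H$} if the balanced pairs have volume greater than $1-\eps'$.
\end{definition}

In particular, the cells of a balanced family have total area greater than $1-\eps'$.

\begin{definition}
Let $f$ be triangular on $\Sigma_{[j,k]}$. A \emph{device} for $f$ is a family of cells $\mcd$ in $\Sigma_j$ together with a smooth path $(\Phi_t)_{t\in\br}$ of triangular maps of $\Sigma_{[j,k]}$ such that:
\begin{enumerate}
\item $\bar f$ permutes the cells, and some positive power of $\bar f$ is the identity on all of them,
\item every $\Phi_t$ commutes with $f$, $\Phi_0=\id$ and $\Phi_{t+1}=\Phi_t\Phi_1$,
\item every $\bar\Phi_t$ preserves each cell $D$, and $\bar\Phi_1$ is Bernoulli on an invariant set $D^\circ\subseteq D$ of area greater than $(1-\eps')|D|$.
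\end{enumerate}
A triangular map $h$ of $\Sigma_{[0,k]}$ is \emph{admissible} for the device if it has the form
\[
h(c,x)=(h_0(c),\Psi_cx),\qquad c\in\Sigma_{[0,j-1]},\quad x\in\Sigma_{[j,k]},
\]
where each $\Psi_c$ lies in the group generated by the $\Phi_t$.
\end{definition}

The admissible maps form a group. If $\mcd$ is balanced for $H$ and $h$ is admissible, then $\mcd$ is balanced for $Hh$, because $W(Hh,c)=\bar\Psi_c^{-1}W(H,h_0(c))$ and $\bar\Psi_c$ preserves each cell.

\subsection{Building Cells}

\begin{lemma}\label{cells}
Let $H$ be triangular on $\Sigma_{[0,k]}$ and let $R$ be a rational translation of $\Sigma_j$. There are linear coordinates $(z,s)\in\bt^2$ on $\Sigma_j$ in which $R(z,s)=(z+p/q,s)$, and a smooth $1/q$-periodic function $w(z)$ of mean zero, with the following property. For every integer $Q\ge1$ there are a family of cells balanced for $H$ and a smooth path $(\varphi_t)$ of area preserving diffeomorphisms of $\Sigma_j$ such that:
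\begin{enumerate}
\item on each cell $w$ is constant and equal to $1$ or $-1$, and a continuous lift of $s$ varies by at most $2$,
\item the translations by $(1/q,0)$ and $(0,1/Q)$ permute the cells and commute with the $\varphi_t$,
\item $\varphi_t$ is the identity off the cells, and on each cell it is a path as in Fact \ref{katok}.
\end{enumerate}
\end{lemma}

\pf Let $1_W(c,y)$ be the indicator function of $y\in W(H,c)$. Choose a trigonometric polynomial $\chi(c,y)$ that approximates it closely in $L^1$.

The map $R$ is translation by $(p/q)e$ for some primitive $e\in\bz^2$. Complete $e$ to a basis $e,e'$, and use the coordinates $y=ze+s(e'+Ne)$. For large $N$ no non-zero $y$-frequency of $\chi$ annihilates $e'+Ne$. Then the average of $\chi(c,\cdot)$ over each circle $\{z=\mbox{const}\}$ equals its average over $\Sigma_j$. Choose $w$ smooth, $1/q$-periodic, of mean zero, and equal to $\pm1$ on finitely many intervals of total length greater than $1-\eps'/4$.

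Given $Q$, cut $\bt^2$ into a grid of rectangles with sides $1/(qn)$ and $1/Q$, and apply the shear $(z,s)\mapsto(z,s+qnz)$. On each resulting parallelogram $z$ varies by $1/(qn)$, the lift of $s$ varies by at most $2$, and $s$ is uniformly distributed modulo one. So for large $n$ the average of $\chi(c,\cdot)$ over each parallelogram is uniformly close to its average over $\Sigma_j$. Conditional expectation is a contraction in $L^1$, and $1_W(c,\cdot)$ has mean $1/2$. Hence the conditional expectation of $1_W$, given $c$ and the parallelogram, can be made as close to $1/2$ in $L^1$ as we please, by choosing first $\chi$, then $N$, then $n$.

Discard the parallelograms on which $w$ is not identically $1$ or identically $-1$. For large $n$ their area is less than $\eps'/2$. The group generated by the translations in item 2 permutes the remaining parallelograms freely. In one parallelogram from each orbit choose a disc that fills nearly all of it, and put on this disc the path from Fact \ref{katok}. Transport the discs and the paths by the group. The resulting family is balanced if the approximations were close enough.\qed

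\subsection{The Induction}

\begin{proposition}\label{induction}
Let $0\le j\le k$. Let $H$ be triangular on $\Sigma_{[0,k]}$, and let $f$ be a triangular map of $\Sigma_{[j,k]}$ with a device whose cells are balanced for $H$. Let $R$ be a rational translation of $\Sigma_{[0,j-1]}$, let $\sigma\in(0,1)$ and let $a\ge1$. Then there are an admissible $h$ and a rational translation $R_1$ of $\Sigma_{[0,j-1]}$ such that:
\begin{enumerate}
\item $h(R_1\times f)h^{-1}$ lies in any prescribed $C^\infty$-neighborhood of $R\times f$,
\item for $Hh(R_1\times f)h^{-1}H^{-1}$, some interval $[a,b]$ contains an $(\eps,\sigma)$-cascade for $(P^j,\dots,P^1)$.
\end{enumerate}
\end{proposition}

\pf For $j=0$ take $h=\id$. Let $j\ge1$ and assume the proposition for $j-1$.

It is enough to find $h$ and $R_1$ satisfying item 1 that give a single episode $(\theta,a,b,\tau)$ of $P^j$ with $\theta<\sigma/8$. Indeed, the cells are still balanced for $Hh$, so we can start again with $Hh$, $R_1$ and $8\tau+1$ in place of $H$, $R$ and $a$. By Lemma \ref{open} the earlier episodes survive if the later perturbations are small enough. After $\lceil\sigma^{-8}\rceil$ rounds we have a cascade, and the product of the conjugating maps is admissible.

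Let $(\mcd,(\Phi_t))$ be the device. Write $R=R'\times R''$ on $\Sigma_{[0,j-2]}\times\Sigma_{j-1}$. Apply Lemma \ref{cells} to $H$ and $R''$, obtaining coordinates $(z,s)$ on $\Sigma_{j-1}$ and a function $w$, with $R''(z,s)=(z+p/q,s)$.

\medskip
\noindent{\bf Step 1: starting the drift.} The map
\[
(z,s,y)\mapsto(z,\;s\bmod1,\;\Phi_sy)
\]
presents $\Sigma_{[j-1,k]}$ as the quotient of $\bt\times\br\times\Sigma_{[j,k]}$ by $(z,s+1,y)\sim(z,s,\Phi_1y)$. Let $\zeta$ be an area preserving diffeomorphism of the cylinder $\bt\times\br$ that commutes with $s\mapsto s+1$. Then $\zeta\times\id$ descends to the triangular map
\[
\hat\zeta(z,s,x)=(z',s',\Phi_{s'}\Phi_s^{-1}x),\qquad(z',s')=\zeta(z,s).
\]
The correspondence $\zeta\mapsto\hat\zeta$ is a continuous homomorphism, and $\hat\zeta$ commutes with $\id\times f$. For $\alpha\in\br$ and a smooth function $v$ on $\bt$ put
\[
\zeta_{\alpha,v}(z,s)=(z+\alpha,s+v(z)),\qquad f_{\alpha,v}=\hat\zeta_{\alpha,v}\circ(\id\times f).
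\]
Then $f_{p/q,0}=R''\times f$. Choose $Q$ so large that $f'=f_{p/q,\,w/Q}$ is as close to $R''\times f$ as we need.

Take the cells $\mcd'$ and the path $\varphi_t$ that Lemma \ref{cells} provides for this $Q$. Lift $\varphi_t$ to the map $\tilde\varphi_t$ of the cylinder that preserves each lifted cell and is the identity elsewhere. On each lifted cell $\zeta_{p/q,\,w/Q}$ is the translation by $(p/q,\pm1/Q)$. So it permutes the lifted cells and commutes with $\tilde\varphi_t$. It follows that $\mcd'$ and the maps $\Phi'_t=\hat{\tilde\varphi}_t$ form a device for $f'$. Its cells are balanced for $H$. A map that is admissible for this new device is also admissible for the old one.

\medskip
\noindent{\bf Step 2: the drift makes $P^j$ spread.} We claim that there is a $\theta\in(0,\sigma/8)$ with the following property. For every $h'$ admissible for the new device and every translation $R_1'$ of $\Sigma_{[0,j-2]}$, if
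\[
G=h'(R_1'\times f')h'^{-1},
\]
then $P^j$ is $(\theta,\eps)$-spread for $HGH^{-1}$ at every length $m$. It is essential that $\theta$ does not depend on $h'$ or $R_1'$.

Write a point of $\Sigma_{[0,k]}$ as $(c,\Phi_sy)$, where $c\in\Sigma_{[0,j-1]}$ has $\Sigma_{j-1}$-coordinate $(z,s)$ with $s\in[0,1)$. Given $c$, the point $y$ is uniformly distributed on $\Sigma_{[j,k]}$. On each fiber over $\Sigma_{[0,j-2]}$, the map $G^t$ acts as $f'^t$ followed by a map $\hat\zeta$, where $\zeta$ preserves each lifted cell. So if $(z,s)$ lies in a cell of $\mcd'$ then
\[
G^t(c,\Phi_sy)=(c_t,\Phi_{s_t}f^ty),\qquad|s_t-s-w(z)t/Q|\le2,
\]
where $c_t$ and $s_t$ depend only on $c$. Put $n_t=\lfloor s_t\rfloor$. No integer occurs more than $5Q$ times among the $n_t$.

Suppose also that the $\Sigma_j$-coordinate $\bar y$ of $y$ lies in $D^\circ$ for some $D\in\mcd$. Then the $P^j$-symbol of $HG^t(c,\Phi_sy)$ is $1_{K_t}(\bar\Phi_1^{\,n_t}\bar y)$, where
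\[
K_t=D^\circ\cap\bigl(\bar\Phi_{s_t-n_t}\bar f^{\,t}\bigr)^{-1}W(H,c_t).
\]
Only finitely many maps $\bar f^{\,t}|_D$ occur, $s_t-n_t\in[0,1]$, and $c_t$ ranges over a compact space. So all the $K_t$ lie in one totally bounded family, which does not depend on $h'$, $R_1'$ or $m$.

The $\Sigma_j$-coordinate of $G^t(c,\Phi_sy)$ lies in the cell $\bar f^{\,t}D$. Call $t$ balanced if this coordinate forms a balanced pair with $c_t$. This depends only on $c$ and $D$. At a balanced time the relative measure of $K_t$ in $D^\circ$ lies in $[1/3,2/3]$. As $G$ preserves volume, the points with more than $m/10$ unbalanced times in $[0,m)$ have volume at most $10\eps'$.

Discard these points, the points with $(z,s)$ outside the cells of $\mcd'$, and the points with $\bar y$ outside the sets $D^\circ$. For each remaining pair $(c,D)$ apply Lemma \ref{scenery} to $\bar\Phi_1$ on $D^\circ$, with $L=5Q$. The total volume discarded, including the exceptional sets of that lemma, is at most $14\eps'<\eps$. Let $\kappa$ be the least of the constants the lemma gives for the finitely many cells. Integrating over $(c,D)$ proves the claim for any $\theta<\min(\sigma/8,\kappa/(5Q))$.

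\medskip
\noindent{\bf Step 3: the inner cascade.} Apply the inductive hypothesis to $H$, $f'$, the new device, $R'$, $\theta$ and $a$. It gives $h'$ and a rational $R_1'$ such that $G=h'(R_1'\times f')h'^{-1}$ is as close to $R'\times f'$ as we need, and such that for $HGH^{-1}$ some interval $[a,b]$ contains an $(\eps,\theta)$-cascade for $(P^{j-1},\dots,P^1)$. By Step 2, $P^j$ is $(\theta,\eps)$-spread at every length in $[a,b]$. Both properties persist under small perturbations of $G$.

\medskip
\noindent{\bf Step 4: cancelling the drift.} Let $\alpha$ be a rational close to $p/q$ with large denominator $q_1$, and put
\[
w_1(z)=w(z)-\frac1{q_1}\sum_{i<q_1}w(z+i/q_1).
\]
Since $w$ is smooth and has mean zero, $w_1\to w$ in the $C^\infty$-topology as $q_1\to\infty$. So we can choose $\alpha$ to make
\[
G_1=h'(R_1'\times f_{\alpha,\,w_1/Q})h'^{-1}
\]
as close to $G$ as we need. The function $w_1$ sums to zero over each orbit of $z\mapsto z+\alpha$. Hence the smooth function $u(z)=(q_1Q)^{-1}\sum_{i<q_1}i\,w_1(z+i\alpha)$ satisfies $u(z+\alpha)-u(z)=w_1(z)/Q$. This means that $\zeta_{\alpha,\,w_1/Q}=\zeta_{0,u}\,\zeta_{\alpha,0}\,\zeta_{0,u}^{-1}$. Therefore
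\[
G_1=h(R_1\times f)h^{-1},\qquad h=h'\circ(\id\times\hat\zeta_{0,u}),
\]
where $R_1$ is the product of $R_1'$ and the translation by $(\alpha,0)$. The map $h$ is admissible for the original device, and $G_1$ is close to $R\times f$.

Choose $\tau\ge b$ so that $R_1^\tau=\id$ and $\bar f^{\,\tau}$ is the identity on the cells of $\mcd$. Then $(R_1\times f)^\tau$ fixes the coordinates in $\Sigma_{[0,j]}$ on a set of volume greater than $1-\eps'$. Since $Hh$ is triangular, the same is true of $(HG_1H^{-1})^\tau$. So $P^j$ is $\eps$-rigid at time $\tau$, and $(\theta,a,b,\tau)$ is the required episode.\qed

\section{The Proof of the Main Theorem}

We first prove Theorem \ref{sharp}.

\pf Let $\mathcal A$ be the $C^\infty$-closure of the set of maps $HRH^{-1}$, where $H$ is triangular on $\Sigma_{[0,k]}=\bt^{2k+2}$ and $R$ is a rational translation. This is a Polish space of volume preserving diffeomorphisms. The periodic maps are dense in it, so the maps of zero entropy are residual. The conjugates of ergodic translations by triangular maps are also dense in it, so the ergodic maps are residual.

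Fix $\eps\in(0,1/10)$ and $\sigma\in(0,1)$. By Lemma \ref{open}, the maps in $\mathcal A$ that have an $(\eps,\sigma)$-cascade for $(P^k,\dots,P^1)$ form an open set. To see that it is dense, consider $H(R\times f)H^{-1}$, where $R$ and $f$ are rational translations of $\Sigma_{[0,k-1]}$ and $\Sigma_k$. Lemma \ref{cells} with $Q=1$ gives a device for $f$ whose cells are balanced for $H$. Proposition \ref{induction} with $j=k$ then gives maps $Hh(R_1\times f)h^{-1}H^{-1}$ that have a cascade and are arbitrarily close to the given map. They lie in $\mathcal A$, since $R_1\times f$ is a rational translation.

An $(\eps,\sigma)$-cascade is also a cascade for all larger values of $\eps$ and $\sigma$. So we may intersect over a sequence of values tending to zero. We conclude that a residual set of maps in $\mathcal A$ are ergodic, have zero entropy and have depth at least $k$.\qed

We can now prove Theorem \ref{main}.

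\pf If $d=2k+2$, take the map from Theorem \ref{sharp}. If $d=2k+3$, take its product with a circle rotation chosen so that the product is ergodic; all but countably many rotations will do. In both cases the map has zero entropy and depth at least $k$. Any smooth system having it as a factor also has depth at least $k$, and so has dimension at least $2k$ by Theorem \ref{inequality}.\qed

Finally we prove Theorem \ref{analytic} and Corollary \ref{nomodel}.

\pf Intersect the sets given by Lemmas \ref{dense} and \ref{ergodic}, over all $k$ and over a sequence of values of $\eps$ and $\sigma$ tending to zero. This gives a residual subset of $\bt^{\mathbb N}$ on which every product $T_{\alpha_1}\times\dots\times T_{\alpha_k}$ is ergodic, has zero entropy and has depth at least $k$. Its smooth dimension is at least $2k$ by Theorem \ref{inequality}, and it acts on a manifold of dimension $4k$.

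The infinite product is the inverse limit of the finite ones. It is therefore ergodic, of zero entropy and of infinite depth. By Theorem \ref{inequality} it is not a factor of a smooth system.\qed

\begin{thebibliography}{99}

\bibitem{Aa} J. Aaronson, Relative complexity of random walks in random sceneries, \emph{Ann. Probab.} 40 (2012), 2460--2482.

\bibitem{AK} D. V. Anosov and A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \emph{Trans. Moscow Math. Soc.} 23 (1970), 1--35.

\bibitem{CV} N. Carrasco-Vargas, Isomorphisms and slow entropy of deterministic $[T,T^{-1}]$ systems, arXiv:2609.13589.

\bibitem{CP} S.-N. Chow and K. J. Palmer, On the numerical computation of orbits of dynamical systems: the higher dimensional case, \emph{J. Complexity} 8 (1992), 398--423.

\bibitem{DP} D. Dou and K. K. Park, Entropy dimension for deterministic walks in random sceneries, arXiv:1809.02086.

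\bibitem{FK} B. Fayad and A. Katok, Constructions in elliptic dynamics, \emph{Ergodic Theory Dynam. Systems} 24 (2004), 1477--1520.

\bibitem{FW} M. Foreman and B. Weiss, Measure preserving diffeomorphisms of the torus are unclassifiable, \emph{J. Eur. Math. Soc.} 24 (2022), 2605--2690.

\bibitem{GS} M. Goldstein and W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, \emph{Ann. of Math.} 154 (2001), 155--203.

\bibitem{Ha} P. R. Halmos, \emph{Lectures on Ergodic Theory}, Mathematical Society of Japan, 1956.

\bibitem{K79} A. Katok, Bernoulli diffeomorphisms on surfaces, \emph{Ann. of Math.} 110 (1979), 529--547.

\bibitem{K80} A. Katok, Smooth non-Bernoulli $K$-automorphisms, \emph{Invent. Math.} 61 (1980), 291--299.

\bibitem{KT} A. Katok and J.-P. Thouvenot, Slow entropy type invariants and smooth realization of commuting measure-preserving transformations, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997), 323--338.

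\bibitem{Kz} Y. Katznelson, Ergodic automorphisms of $T^n$ are Bernoulli shifts, \emph{Israel J. Math.} 10 (1971), 186--195.

\bibitem{Ku} A. G. Kushnirenko, An upper bound for the entropy of a classical dynamical system, \emph{Dokl. Akad. Nauk SSSR} 161 (1965), 37--38.

\bibitem{LT} D. Lind and J.-P. Thouvenot, Measure-preserving homeomorphisms of the torus represent all finite entropy ergodic transformations, \emph{Math. Systems Theory} 11 (1977/78), 275--282.

\bibitem{McD} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics 1989}, Cambridge University Press, 148--188.

\bibitem{Mo} J. Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965), 286--294.

\bibitem{vN} J. von Neumann, Zur Operatorenmethode in der klassischen Mechanik, \emph{Ann. of Math.} 33 (1932), 587--642.

\bibitem{OAI} OpenAI, A zero-entropy system without a smooth positive-volume model, preprint, September 2026, github.com/openai/math.

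\bibitem{Pe} Ya. B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} 32 (1977), no. 4, 55--114.

\bibitem{Sm} S. Smale, Diffeomorphisms of the 2-sphere, \emph{Proc. Amer. Math. Soc.} 10 (1959), 621--626.

\end{thebibliography}

\end{document}
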